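# Boundary rigidity on manifolds of low regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple surface with a $C^2$ metric is determined by its boundary distances among all $C^{1,1}$ metrics. The same holds for every metric in a $C^{1,1}$ neighbourhood of such a metric. There is no curvature assumption, and the competing metric need not be simple or close to the first one. In every dimension we prove boundary rigidity in a $C^{1,1}$ neighbourhood of any smooth simple metric whose X-ray transform on 2-tensors is solenoidally injective.

Both results rest on an estimate for the transport equation that survives small Lipschitz perturbations of the geodesic vector field.

## 1. Introduction

How rough can a medium be and still be determined by its travel times? Michel [Mic81] conjectured that a simple Riemannian manifold is determined up to isometry by the distances between its boundary points. For smooth surfaces this is the theorem of Pestov and Uhlmann [PU05]. In higher dimensions Stefanov and Uhlmann [SU05] proved uniqueness near solenoidally injective metrics, in a $C^k$ neighbourhood with $k$ large.

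Ilmavirta and Kykkänen [IK23, IK24] studied the linearized problem for $C^{1,1}$ metrics, treating 2-tensors under the assumption of non-positive curvature. This is the lowest Hölder class in which a geodesic is determined by its initial velocity [Har50]. Their motivation was the nonlinear problem of travel time tomography, and that is the problem we address here, on the same regularity scale.

### 1.1. Main results

Let $M$ be the closed unit ball of $\mathbb R^n$, $n\ge2$. We write $d_g$ for the restriction to $\partial M\times\partial M$ of the distance function of a metric $g$ on $M$. Simplicity and solenoidal injectivity are defined in section 2.1.

**Theorem 1.** *Let $n=2$ and let $g_*$ be a simple $C^2$ metric. There is $\varepsilon>0$ with the following property. If $\|g-g_*\|_{C^{1,1}}<\varepsilon$ and $\tilde g$ is any $C^{1,1}$ metric on $M$ with $d_{\tilde g}=d_g$, then $g=\psi^*\tilde g$ for a $C^{2,1}$ diffeomorphism $\psi$ of $M$ that fixes $\partial M$ pointwise.*

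In particular, every simple $C^2$ surface is boundary rigid among all $C^{1,1}$ metrics.

**Theorem 2.** *Let $n\ge2$ and let $g_*$ be a smooth simple metric whose X-ray transform on 2-tensors is solenoidally injective. There is $\varepsilon>0$ with the following property. If $g$ and $\tilde g$ are within $\varepsilon$ of $g_*$ in the $C^{1,1}$ norm and $d_{\tilde g}=d_g$, then $g=\psi^*\tilde g$ for a $C^{2,1}$ diffeomorphism $\psi$ of $M$ that fixes $\partial M$ pointwise.*

The hypothesis on $g_*$ holds for simple metrics that are non-positively curved [PS88] or real analytic [SU05]. Analytic metrics are dense in $C^2$. Hence local boundary rigidity holds on an open and dense set of simple $C^2$ metrics.

### 1.2. Regularity discussion

In both theorems the curvatures of $g$ and $\tilde g$ may be discontinuous everywhere. The roles of the two metrics in theorem 1 are different.

For $g$ we construct first integrals of the geodesic flow in the Sobolev space $H^1$. A Lipschitz conjugacy of flows preserves this space, and it is also the energy space of the Pestov identity. This is why $\tilde g$ only needs to be $C^{1,1}$.

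The construction uses an estimate in $H^{-1}$, where the discontinuous part of the curvature of $g$ enters as an error term. We can absorb this term only when it is small. We therefore do not prove rigidity for two arbitrary simple $C^{1,1}$ metrics on a surface.

In theorem 2 we linearize a generating function of the conjugacy, rather than the boundary distance function. The quadratic error is then controlled by the $C^{1,1}$ norm, and no derivatives are lost. The global problem for $n\ge3$ is not settled here.

### 1.3. Related results

Non-positively curved surfaces were treated by Croke [Cro90] and negatively curved ones by Otal [Ota90]. The closest predecessor of theorem 1 is due to Lam [Lam23]. He showed that boundary distances determine the Dirichlet-to-Neumann map of a simple $C^{17}$ surface, and that they determine a $C^{1,1}$ metric on the boundary. For the linear problem in finite regularity see also [KMS26].

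The closest predecessors of theorem 2 are [SU05], the local result of [CDS00] under a curvature bound, and the theorem of Burago and Ivanov [BI10] for metrics $C^2$ close to the Euclidean one. In dimension three and higher, smooth metrics with a strictly convex foliation are covered by [SUV21]. Simple manifolds need not have such a foliation [Ama26, Lam26]. See [Yi26] for a recent account of Michel's conjecture.

The proof of theorem 1 follows the plan of [PU05], in which the conformal class is recovered first. Transferring fibrewise holomorphic first integrals from one metric to the other is the form this plan takes in [GLP25]. The last step is Croke's proof [Cro91] of Mukhometov's conformal rigidity theorem, and the sign argument in lemma 3 is from [LSU03]. Defect measures for equations with $C^1$ coefficients are studied in [BDL24].

## 2. Proof of the main theorems

### 2.1. Basic definitions and notation

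**Metrics.** A $C^2$ metric on $M$ is *simple* if $\partial M$ is strictly convex and every exponential map is a $C^1$ diffeomorphism from its domain onto $M$. A *chord* is a geodesic of $M$ joining two boundary points.

A smooth simple metric is *solenoidally injective* if the following holds. Every smooth symmetric 2-tensor field with zero integral over all chords is the symmetrized covariant derivative of a smooth 1-form vanishing on $\partial M$.

We fix a simple $C^2$ metric $g_*$. Metrics are extended beyond $M$ by a fixed linear extension operator that is bounded on $C^{1,1}$ and preserves $C^2$ and $C^\infty$. Choose concentric balls $M\Subset M'\Subset M_1$ so close to $M$ that $(M_1,g_*)$ is simple and all concentric spheres between $\partial M$ and $\partial M_1$ are strictly convex. We say that $g$ is *near* $g_*$ if it lies in a sufficiently small $C^{1,1}$ neighbourhood of $g_*$.

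**Function spaces.** We regard $M_1$ as a subset of a flat torus and put $Z=\mathbb T^n\times S^{n-1}$. The norm of $H^s(Z)$ is $\|\cdot\|_s$. Lipschitz norms include the supremum norm. Coefficients of differential operators are cut off outside a neighbourhood of $M'$.

**Surfaces.** Let $n=2$, and let $e_1,e_2$ be the $g$-orthonormal frame obtained from the coordinate frame by the Gram–Schmidt process. We parametrize unit vectors as $\cos\theta\,e_1+\sin\theta\,e_2$ and write $V=\partial_\theta$. The geodesic vector field is
$$X=\cos\theta\,e_1+\sin\theta\,e_2+(a_1\cos\theta+a_2\sin\theta)V$$
with Lipschitz functions $a_1(x),a_2(x)$. It depends continuously on $g\in C^{1,1}$ in the Lipschitz norm, and it is $C^1$ when $g\in C^2$.

Let $u_k$ be the $k$th Fourier mode of $u$ in $\theta$. Then $X=X_++X_-$, where $X_\pm$ maps mode $k$ to mode $k\pm1$. For a function $h(x)$, the equation $X_-h=0$ is the Cauchy–Riemann equation of $g$. Objects belonging to $\tilde g$ carry a tilde.

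### 2.2. Proofs of the theorems

The theorems follow from five lemmas, which are proved in sections 4, 5 and 6. In all of them $g$ is near $g_*$.

**Lemma 3 (Boundary determination).** *Let $\tilde g$ be a $C^{1,1}$ metric with $d_{\tilde g}=d_g$. There is a $C^{2,1}$ diffeomorphism $\psi_0$ of $M$ fixing $\partial M$ so that $\psi_0^*\tilde g-g$ and its first derivatives vanish on $\partial M$. If $g,\tilde g\to g_*$ in $C^{1,1}$, it can be chosen so that $\psi_0^*\tilde g\to g_*$ in $C^{1,1}$.*

We replace $\tilde g$ by $\psi_0^*\tilde g$ and extend it by $g$ to a $C^{1,1}$ metric on $M_1$. The resulting pair, which still satisfies $d_{\tilde g}=d_g$, is called *matched*.

**Lemma 4 (Conjugacy).** *Let $g,\tilde g$ be a matched pair.*

1. *The metric $\tilde g$ has no trapped geodesics, and its chords are shortest paths. Chords of $g$ and $\tilde g$ with the same initial vector have the same length and the same final vector.*
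2. *There is a bi-Lipschitz map $\Phi$ between the unit sphere bundles over $M'$ that conjugates the geodesic flows and is the identity over $M'\setminus M$.*
3. *The homogeneous extension of $\Phi$ to covectors preserves $\xi\cdot dx$. If $g,\tilde g\to g_*$ in $C^{1,1}$, it tends to the identity in the Lipschitz norm on $\frac12\le|\xi|\le2$.*

**Lemma 5 (First integrals).** *Let $n=2$. For all $h$ in a subspace of finite codimension of $C^2(M')$ there is $w\in H^1(M'\times S^1)$ with $Xw=0$ and $w_0=h$.*

**Lemma 6 (Injectivity).** *Let $n=2$ and let $g,\tilde g$ be a matched pair. Suppose that $u\in H^1(M'\times S^1)$ vanishes over $M'\setminus M$ and that $\tilde Xu$ has only the modes $\pm1$. Then $Vu=0$.*

For the last lemma, let $\mathcal X_*$ be the Hamilton vector field of $\frac12|\eta|^2_{g_*}$, where $\eta\in\mathbb R^n$ is a covector. We identify homogeneous functions of $\eta$ with their restrictions to $S^{n-1}$.

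**Lemma 7 (Stable estimate).** *Let $g_*$ be smooth and solenoidally injective. Let $\mathcal X=\alpha\cdot\partial_x+\beta\cdot\partial_\eta$, where $\alpha$ is linear and $\beta$ is quadratic in $\eta$, with coefficients sufficiently close to those of $\mathcal X_*$ in the Lipschitz norm. Let $u\in H^1(Z)$ be homogeneous of degree one, zero for $x\notin M$, and orthogonal to the linear functions of $\eta$ for every $x$. Then*
$$\|u\|_0\le C\|\mathcal Xu-f\|_0$$
*for every quadratic form $f$ in $\eta$ with coefficients in $L^2(M)$. The constant $C$ depends only on $g_*$.*

*Proof of theorem 1.* By lemma 3 we may assume that the pair is matched. Let $z$ be an injective holomorphic coordinate for $g$ on a neighbourhood of $M'$. It exists and is a $C^2$ diffeomorphism, because the Beltrami coefficient of $g$ is in $C^{1,\alpha}$ [AIM09]. The same applies to $\tilde g$.

Let $P$ be a polynomial so that $h=P(z)$ belongs to the subspace of lemma 5, and let $w$ be the corresponding first integral. Put $w^+=w_0+w_2+w_4+\cdots$. Since $Xw=0$, we have $Xw^+=X_-h=0$. Hence $\tilde w=w^+\circ\Phi^{-1}$ is in $H^1$, satisfies $\tilde X\tilde w=0$, and equals $w^+$ over $M'\setminus M$.

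The function $u=\tilde w_{-2}+\tilde w_{-4}+\cdots$ vanishes over $M'\setminus M$ and satisfies $\tilde Xu=\tilde X_+\tilde w_{-2}$. Lemma 6 gives $u=0$, and therefore
$$\tilde X_-\tilde w_0=-\tilde X_+\tilde w_{-2}=0.$$
Thus the restriction of $P(z)$ to $M'\setminus M$ has a $\tilde g$-holomorphic extension $\hat P$ to the interior of $M'$.

This holds for all $P$ in a space $\mathcal A$ of polynomials of finite codimension. Choose a polynomial $Q\ne0$ with $Q,zQ\in\mathcal A$, and a non-constant $P\in\mathcal A$. The function $\hat z=\widehat{zQ}/\hat Q$ is $\tilde g$-meromorphic and equals $z$ outside $M$. By the identity theorem $P(\hat z)=\hat P$, so $\hat z$ has no poles.

By the argument principle $\hat z$ is injective and has the same image as $z$. Therefore $\psi=\hat z^{-1}\circ z$ is a $C^2$ diffeomorphism that is the identity outside $M$, and $\psi^*\tilde g=\lambda^2g$ for a continuous function $\lambda>0$.

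Every $g$-chord $\gamma$ is a shortest path, and $\psi\circ\gamma$ has the same endpoints. Since $d_{\tilde g}=d_g$, we get $\int_\gamma\lambda\ge\int_\gamma1$. We apply Santaló's formula, and then repeat the argument with the metrics interchanged. This gives
$$\int_M\lambda\,dV_g\ge\int_M dV_g,\qquad \int_M\lambda\,dV_g\ge\int_M\lambda^2\,dV_g .$$
Adding these inequalities yields $\int_M(\lambda-1)^2dV_g\le0$. Thus $\psi$ is an isometry. It is $C^{2,1}$ by the transformation law of the Christoffel symbols. ∎

*Proof of theorem 2.* By lemma 3 we may assume that the pair is matched and that both metrics are as close to $g_*$ as we wish. Write $\Phi(x,\xi)=(y,\eta)$.

By lemma 4 the map $(x,\xi)\mapsto(x,\eta)$ is bi-Lipschitz, so $S=y\cdot\eta$ can be regarded as a function of $(x,\eta)$. From $\eta\cdot dy=\xi\cdot dx$ we get
$$dS=\xi\cdot dx+y\cdot d\eta .$$
Hence $S-x\cdot\eta$ is homogeneous of degree one, vanishes for $x\notin M$, and is small in $C^{1,1}$.

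Projecting orthogonally in $L^2(S^{n-1})$ onto linear functions, we write
$$S=\psi(x)\cdot\eta+u(x,\eta).$$
Both $\psi-\mathrm{id}$ and $u$ vanish outside $M$ and are small in $C^{1,1}$. In particular $\psi$ is a diffeomorphism of $M$ fixing the boundary.

Let $H=\frac12|\xi|_g^2$ and $A=d\psi^T$. The identity $H=\tilde H\circ\Phi$ reads
$$H(x,A\eta+\partial_xu)=\tilde H(\psi+\partial_\eta u,\eta).$$
We expand the left side at $(x,A\eta)$ and the right side at $(\psi(x),\eta)$. Since both Hamiltonians are $C^{1,1}$, we obtain
$$\mathcal Xu=f+R,\qquad |R|\le C(|u|^2+|\nabla u|^2)\quad\text{on }Z,$$
where
$$\mathcal X=\partial_\xi H(x,A\eta)\cdot\partial_x-\partial_x\tilde H(\psi,\eta)\cdot\partial_\eta,\qquad f=\tilde H(\psi,\eta)-H(x,A\eta).$$
The coefficients of $\mathcal X$ contain only one derivative of $\psi$ and of $\tilde g$. They are therefore Lipschitz close to those of $\mathcal X_*$, and lemma 7 applies.

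Integration by parts gives
$$\int|\nabla u|^4\le C\|u\|_{C^{1,1}}\int|u|\,|\nabla u|^2 .$$
By the Cauchy–Schwarz inequality, $\big\||\nabla u|^2\big\|_0\le C\|u\|_{C^{1,1}}\|u\|_0$. Consequently
$$\|u\|_0\le C\|R\|_0\le C\|u\|_{C^{1,1}}\|u\|_0 .$$
When $\varepsilon$ is small this forces $u=0$. Then $f=0$, which says that $\psi^*\tilde g=g$. As before, $\psi$ is $C^{2,1}$. ∎

## 3. Preliminaries

### 3.1. Geodesics

For a $C^{1,1}$ metric, locally shortest curves are geodesics, short geodesics are uniquely minimizing, and the Gauss lemma holds almost everywhere [Min15]. If $\partial M$ is strictly convex, it follows that shortest paths in $M$ are geodesics that meet $\partial M$ at most at their endpoints.

The Hamilton flow of $|\xi|_g$ preserves $\xi\cdot dx$. To see this, mollify $g$. The approximating flows converge uniformly with bounded Lipschitz constants, so the pullbacks of $\xi\cdot dx$ converge weakly. The flow also preserves the Liouville measure. Santaló's formula therefore holds whenever the boundary is strictly convex and no geodesic is trapped (compare [IK24]).

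Suppose that vector fields converge in the Lipschitz norm to a $C^1$ field $c_*$. Then their flows converge in the Lipschitz norm on bounded time intervals. Indeed, the difference of two nearby trajectories solves a linear equation whose matrix is uniformly close to $Dc_*$ along the limiting trajectory, and Grönwall's inequality applies.

Thus, for $g$ near $g_*$, no geodesic is trapped and $\exp_x$ is bi-Lipschitz on the set of vectors whose geodesics stay in $M'$. Any two points of $M$ are joined by a unique geodesic, which is a shortest path. By the Gauss lemma $d_g$ is $C^1$ off the diagonal.

### 3.2. Commutators

Let $\Psi^m$ denote the classical pseudodifferential operators of order $m$ on $Z$, and let $\Lambda=(1-\Delta)^{1/2}$. We use the commutator theorem of Calderón, in the form due to Coifman and Meyer [CM78]: if $B\in\Psi^1$ and $c$ is Lipschitz, then
$$\|[B,c]\|_{L^2\to L^2}\le C_B\|c\|_{\mathrm{Lip}}.\tag{1}$$
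In particular $\Lambda^{-1}c\Lambda-c$ is compact on $L^2$. For $B\in\Psi^{-1}$ the identity
$$\Lambda[B,c]\Lambda=[\Lambda B\Lambda,c]-[\Lambda,c]B\Lambda-\Lambda B[\Lambda,c]$$
shows that
$$\|[B,c]\|_{H^{-1}\to H^1}\le C_B\|c\|_{\mathrm{Lip}}.\tag{2}$$

### 3.3. Defect measures

Let $v_j\rightharpoonup0$ in $L^2$ of a closed manifold. After passing to a subsequence there is a non-negative measure $\mathsf m$ on the cosphere bundle so that
$$(Bv_j,v_j)\to\int\sigma(B)\,d\mathsf m\qquad\text{for all }B\in\Psi^0$$
(see [Gér91]). The subsequence converges strongly if and only if $\mathsf m=0$.

For vector-valued sequences the measure is matrix-valued. If $Bv_j\to0$, its range lies in $\ker\sigma(B)$ almost everywhere. We pass to such subsequences without further comment.

## 4. Boundary determination and the conjugacy

*Proof of lemma 3.* By section 3.1, $d_g(a,b)<d_g(a,c)+d_g(c,b)$ for any three distinct boundary points. Since $d_{\tilde g}=d_g$, a $\tilde g$-shortest path between two boundary points meets $\partial M$ only at its ends. It is therefore a geodesic.

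Letting $b\to a$ in $d_{\tilde g}(a,b)=d_g(a,b)$ shows that the metrics induced on $\partial M$ agree.

Let $r=1-|x|$. Given vector fields $Y_1\in C^{1,1}$ and $Y_2\in C^{0,1}$ along $\partial M$, Whitney's extension theorem provides $Y\in C^{2,1}$ with
$$Y=0,\qquad\partial_rY=Y_1,\qquad\partial_r^2Y=Y_2\qquad\text{on }\partial M,$$
and with the corresponding norm bound. If $\partial_r+Y_1$ points inwards, then $\mathrm{id}+Y$ embeds a thin collar. By the uniqueness of collars it agrees near $\partial M$ with a $C^{2,1}$ diffeomorphism of $M$. When $Y$ is small it is itself such a diffeomorphism.

First choose $Y_1$ so that this diffeomorphism takes the unit normal of $g$ to that of $\tilde g$. After pulling back we have $\tilde g=g$ on $\partial M$. Thus
$$\tilde g-g=rk+O(r^2)$$
for a Lipschitz tensor field $k$ along $\partial M$.

Suppose that $k(v,v)\neq0$ for some $v\in T_a\partial M$, and let $b\to a$ in the direction $v$. For both metrics the shortest path from $a$ to $b$ is a geodesic through the interior, and its direction tends uniformly to that of $v$. Along both paths $(\tilde g-g)(\dot\gamma,\dot\gamma)$ then has the strict sign of $k(v,v)$, except at the endpoints. If this sign is negative, the $g$-geodesic shows that $d_{\tilde g}(a,b)<d_g(a,b)$. If it is positive, the $\tilde g$-geodesic shows the opposite inequality. Hence $k$ vanishes on $T\partial M$.

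We can therefore write $k=dr\otimes\beta+\beta\otimes dr$ for a Lipschitz 1-form $\beta$. Pulling back once more, with $Y_1=0$ and $Y_2=-\beta^\sharp$, removes $k$.

If $g,\tilde g\to g_*$, both diffeomorphisms tend to the identity in $C^{2,1}$. The last claim follows because the second derivatives of $g_*$ are uniformly continuous. ∎

*Proof of lemma 4.* The boundary is strictly convex for both metrics, so their chords are transversal to it. Let $\gamma$ be a $\tilde g$-shortest path from $a$ to $b$, where $a,b\in\partial M$ are distinct. The first variation formula gives
$$d_{\tilde g}(a',b)\le d_{\tilde g}(a,b)-\langle\dot\gamma(0),a'-a\rangle+o(|a'-a|),\qquad a'\in\partial M.$$
Since $d_{\tilde g}=d_g$ is differentiable, the tangential part of $\dot\gamma(0)$ equals that of the initial vector of the $g$-chord from $a$ to $b$. Both are inward unit vectors, so they are equal. The same argument applies at $b$.

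Every inward unit vector is the initial vector of a $g$-chord. This proves the claims about chords.

Consider the $\tilde g$-unit vectors over $M'$ whose geodesics leave $M'$ in backward time. This set is open. It is closed because chords have bounded length and the spheres outside $M$ are strictly convex. By connectedness it contains all unit vectors, which completes the proof of item 1.

Let $\phi_t$ and $\tilde\phi_t$ be the geodesic flows. Given a $g$-unit vector over $M'$, choose $t\ge0$ so that $\phi_{-t}$ takes it to a vector over the interior of $M_1\setminus M'$. Near the given vector put
$$\Phi=\tilde\phi_t\circ\phi_{-t}.$$
This is independent of $t$, it is locally Lipschitz, and it conjugates the flows. By item 1 it is the identity over $M'\setminus M$, and the symmetric construction gives its inverse. This proves item 2. Item 3 follows from section 3.1, applied to finitely many such local representations. ∎

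## 5. Estimates for the transport equation

We identify the unit sphere bundle of $g_*$ with $M_1\times S^{n-1}$ in one of two ways. For lemma 5 we use the orthonormal frame. For lemma 7 we use the radial projection of unit covectors to the Euclidean sphere.

In both cases we work with a $C^1$ vector field $c_*=\varrho X_*$, where $\varrho>0$ and $X_*$ is the geodesic vector field of $g_*$. In the first case $\varrho=1$. In the second, $c_*$ is the field induced by $\mathcal X_*$.

Points of $Z$ are written $(x,\omega)$ and covectors $\zeta=(\zeta_h,\zeta_v)$. Let $p=\zeta(c_*)$. Its Hamilton field $H_p$ is continuous and generates the cotangent lift of the flow. For $\zeta_v=0$ and $\zeta_h\ne0$, the symbol $p$ is a non-zero linear function of $\omega$.

### 5.1. An escape function

**Lemma 8.** *Let $s\in\{-1,0\}$ and let $\beta$ be a continuous function on $Z$. There is a smooth real symbol $a=\langle\zeta_v,\ell\rangle$, with $\ell$ homogeneous of degree $2s-1$ in $\zeta$, so that*
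$$H_pa-\beta a>0\qquad\text{on }\{p=0,\ \zeta\ne0\}\text{ over }M'.$$

*Proof.* We work over a compact neighbourhood of $M'$ in the interior of $M_1$. Let $t$ be the time since a geodesic entered $M_1$, and let a dot denote differentiation along the unit speed flow.

The differential of the contact form identifies covectors with $p=0$ with pairs $(J,\dot J)$ of normal vectors. Under this identification the lifted flow is the Jacobi equation, and $J$ is the vertical part of the covector up to sign.

There are no conjugate points. The Jacobi fields that vanish at $t=0$ therefore define a continuous symmetric solution $U$ of the Riccati equation $\dot U+U^2+R=0$, where $R$ is the curvature operator. Put
$$q=\langle J,\dot J-UJ\rangle+\delta e^{\kappa t}|J|^2,\qquad\kappa=2+2\sup|U|,$$
and choose $\delta>0$ so that $\delta e^{\kappa t}\le\frac12$. The derivative of the first term is $|\dot J-UJ|^2$. Hence
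$$\dot q\ge\tfrac12|\dot J-UJ|^2+\delta|J|^2>0 .$$
We extend $q$ to all covectors by projecting along the contact form. It is then a quadratic form divisible by $\zeta_v$, in the sense of the lemma.

Let $N(\zeta)$ be the squared length of $\zeta$ after it has been transported back to $t=0$. This is a positive definite quadratic form with $\dot N=0$. Let $\mu$ solve $\dot\mu=\beta/\varrho$ with $\mu=0$ at $t=0$. The symbol $a=e^\mu qN^{s-1}$ satisfies
$$H_pa-\beta a=\varrho\,e^\mu N^{s-1}\dot q>0\qquad\text{on }\{p=0\}.$$

It remains to make $a$ smooth. The function $\mu$ and the coefficients of $q$ and $N$ are continuous and have continuous derivatives along $c_*$. By Friedrichs' lemma their mollifications converge uniformly together with these derivatives. The expression $H_pa$ involves only the coefficients, their derivatives along $c_*$, and the continuous matrix $Dc_*$. Thus mollifying the coefficients preserves both the form of $a$ and the strict inequality. ∎

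### 5.2. A compactness lemma

Let $s\in\{-1,0\}$ and
$$L_ju=\operatorname{div}(c_ju)+b_ju .$$
We assume that $c_j\to c_*$ in the Lipschitz norm and that $b_j$ converges in $L^\infty$ to a continuous function $b_*$. If $s=-1$, we take $b_j=0$. Let $\mathcal F$ be a finite sum of spaces of spherical harmonics.

**Lemma 9.** *Let $u_j\in H^1(Z)$ be supported over $M'$ and converge weakly to zero in $H^s$. Suppose that*
$$\|L_ju_j-f_j\|_s\to0,$$
*where $f_j$ is a function of $x$ with values in $\mathcal F$. Let $\mathsf n$ be a matrix-valued defect measure of $\Lambda^{s-1}f_j$ on the cosphere bundle of $\mathbb T^n$. Assume that, at $\mathsf n$-almost every $(x,\zeta_h)$, no non-zero function in the range of $\mathsf n$ vanishes identically on $\{\omega:p(x,\omega;\zeta_h,0)=0\}$. Then a subsequence of $u_j$ tends to zero in $H^s$.*

*Proof.* Let $\mathsf m$ be a defect measure of $\Lambda^su_j$. It is supported over $M'$. We write $c_j=\sum_kc_j^kY_k$, where the $Y_k$ are fixed smooth divergence-free vector fields spanning $TZ$.

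We first show that $f_j$ is negligible. By section 3.2,
$$\Lambda^{s-1}f_j=\sum_k\Lambda^{-1}Y_k\,c_*^k\,\Lambda^su_j+o(1)\qquad\text{in }L^2(Z),$$
where we may take the $Y_k$ to be Killing fields, so that they commute with $\Lambda$. The defect measure of the left side on $Z$ is therefore $p^2\mathsf m$.

On the other hand $f_j$ takes values in $\mathcal F$. Let $e_\alpha$ be a basis of $\mathcal F$. The same measure is then concentrated on $\zeta_v=0$, where it equals
$$\sum_{\alpha,\beta}e_\alpha(\omega)\overline{e_\beta(\omega)}\,d\omega\,d\mathsf n^{\alpha\beta}.$$
Since $\mathsf m$ is finite, $p^{-2}$ is integrable against this measure.

For $F\in\mathcal F$, the integral $\int|F|^2p^{-2}d\omega$ is infinite unless $F$ vanishes on $\{p=0\}$. The hypothesis therefore gives $\mathsf n=0$. We conclude that
$$\|f_j\|_{s-1}\to0\qquad\text{and}\qquad\operatorname{supp}\mathsf m\subset\{p=0\}.\tag{3}$$

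Take $a$ from lemma 8 with $\beta=\operatorname{div}c_*+2b_*$. Let $A\in\Psi^{2s}$ be self-adjoint with principal symbol $a$ over a neighbourhood of $M'$, cut off further away. The form of $a$ implies that
$$A=\sum_kB_kV_k+B_0,$$
where the $V_k$ are rotation fields of the sphere and $B_k,B_0\in\Psi^{2s-1}$. The fields $V_k$ preserve $\mathcal F$, so $\|Af_j\|_{-s}\le C\|f_j\|_{s-1}$. By (3),
$$\big((AL_j+L_j^*A)u_j,u_j\big)=2\operatorname{Re}(L_ju_j,Au_j)\to0.\tag{4}$$

For any operator $L=\operatorname{div}(c\,\cdot)+b$ we have
$$AL+L^*A=\sum_k\big([AY_k,c^k]+c^k[A,Y_k]\big)+Ab+bA .$$
We use (1) if $s=0$, and (2) with $b=0$ if $s=-1$. In either case
$$\|AL+L^*A\|_{H^s\to H^{-s}}\le C_A\big(\|c\|_{\mathrm{Lip}}+\|b\|_{L^\infty}\big).\tag{5}$$

When $c$ and $b$ are smooth, the principal symbol of $AL+L^*A$ is $-H_{\zeta(c)}a+(\operatorname{div}c+2b)a$. Approximate $c_*$ in $C^1$ and $b_*$ uniformly by smooth coefficients. By (5), the left side of (4) then converges to
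$$-\int(H_pa-\beta a)\,d\mathsf m .$$
This integral must vanish. By (3) and lemma 8 the integrand is strictly positive on the support of $\mathsf m$. Hence $\mathsf m=0$. ∎

### 5.3. First integrals

*Proof of lemma 5.* Let $Lu=\operatorname{div}(uX)$, with the divergence taken with respect to $dx\,d\theta$. Put $Tu=Lu-(Lu)_0$. We claim that, for $g$ near $g_*$,
$$\|u\|_{-1}\le C\big(\|Tu\|_{-1}+\|u\|_{-2}\big)\tag{6}$$
for all smooth $u$ supported over the interior of $M'$.

Otherwise there are $g_j\to g_*$ and $u_j$ with $\|u_j\|_{-1}=1$ and $\|T_ju_j\|_{-1}+\|u_j\|_{-2}\to0$. We apply lemma 9 with $s=-1$, with $\mathcal F$ the constants, and with $f_j=(L_ju_j)_0$. Its hypothesis on $\mathsf n$ is automatic, and we reach a contradiction.

By (6), the closure of $T$ as an operator in $H^{-1}$ has closed range and a finite-dimensional kernel $\mathcal N$. For $h\in C^2(M')$ we have $Xh\in H^1$. If $Xh$ annihilates $\mathcal N$, then
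$$Tu\mapsto\int u\,Xh$$
is a well-defined bounded functional on the range of $T$.

By the Hahn–Banach theorem this functional is represented by some $w'\in H^1(Z)$. Since $Tu$ has no zeroth mode, we may take $w'_0=0$. Then $\int w'Lu=\int u\,Xh$ for all test functions $u$, which means that $Xw'=-Xh$ over the interior of $M'$. Take $w=h+w'$. ∎

### 5.4. The stable estimate

*Proof of lemma 7.* Suppose the lemma fails. Then there are $\mathcal X_j\to\mathcal X_*$, $u_j$ and $f_j$ as in the statement, with
$$\|u_j\|_0=1,\qquad\|\mathcal X_ju_j-f_j\|_0\to0 .$$
On functions homogeneous of degree one, $\mathcal X_j$ is an operator $L_j$ of the type considered in section 5.2. We may assume that $u_j\rightharpoonup u$ in $L^2$. Then $u$ is supported over $M$, it is orthogonal to the linear functions, and $f=\mathcal X_*u$ is quadratic in $\eta$.

We first show that $u=0$. We use $g_*$ to identify polynomials in $\eta$ with symmetric tensor fields. On linear functions $\mathcal X_*$ is then the symmetrized covariant derivative. Solving an elliptic Dirichlet problem in $M_1$, we write
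$$f=f^s+\mathcal X_*q,$$
where $f^s$ is divergence free and $q$ is a 1-form that is smooth near $\partial M_1$ and vanishes on it.

Both $f$ and $\mathcal X_*q$ have zero X-ray transform in $M_1$, and hence so does $f^s$. On a smooth simple manifold the normal operator of this transform is pseudodifferential in the interior and elliptic on divergence-free tensors [SU04]. Therefore $f^s$ is smooth.

The function $u-q$ vanishes over $\partial M_1$ and solves $\mathcal X_*(u-q)=f^s$, so it is smooth in the interior. Its component orthogonal to the linear functions is $u$. Thus $u$ and $f$ are smooth and supported over $M$.

Solenoidal injectivity now gives $f=\mathcal X_*q'$ in $M$ for a 1-form $q'$ vanishing on $\partial M$. The difference $u-q'$ is constant along chords and zero at their ends. Hence $u$ is linear in $\eta$, and so $u=0$.

It follows that $u_j\rightharpoonup0$ in $L^2$ and $f_j\rightharpoonup0$ in $H^{-1}$. We next remove the potential part of $f_j$. As an operator in $x$ from linear to quadratic forms, $\mathcal X_*$ has the injective principal symbol $\ell\mapsto ip\,\ell$. The range of this symbol consists exactly of the quadratic forms that vanish on $\{p=0\}$.

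Let $\mathsf P$ be an operator of order $-1$ in $x$ whose symbol is a left inverse of this one near $M$, and whose kernel is supported in $M'\times M'$. Put
$$\ell_j=\mathsf Pf_j,\qquad f_j'=f_j-\mathcal X_j\ell_j .$$
Then $\ell_j\in H^1$ is linear in $\eta$ and tends weakly to zero in $L^2$. The form $f'_j$ is quadratic, and
$$\|\mathcal X_j(u_j-\ell_j)-f_j'\|_0\to0,\qquad\|\mathsf Pf'_j\|_0\to0 .$$
The defect measure of $\Lambda^{-1}f'_j$ is supported over $M$, and its range lies in $\ker\sigma(\mathsf P)$. This kernel contains no non-zero quadratic form that vanishes on $\{p=0\}$.

Lemma 9 with $s=0$ gives $\|u_j-\ell_j\|_0\to0$ along a subsequence. Since $u_j$ is orthogonal to $\ell_j$, we have $\|u_j\|_0\le\|u_j-\ell_j\|_0$. This contradicts $\|u_j\|_0=1$. ∎

## 6. Pestov identity and injectivity

In this section $n=2$ and the pair $g,\tilde g$ is matched. All geometric objects refer to $\tilde g$ unless we say otherwise, and we drop the tildes on $X$ and $X_\pm$. The Gaussian curvature $K$ is a bounded measurable function. Since $\tilde g$ was not assumed to be simple, we first have to show that its index form is positive.

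**Lemma 10.** *Along almost every chord $\gamma\colon[0,\tau]\to M$, the equation $y''+Ky=0$ has a solution that is positive on $[0,\tau]$.*

*Proof.* The field $X$ is differentiable over almost every point of $M$. By Santaló's formula, almost every chord spends zero time in the exceptional set. At such a chord the flow is differentiable, by Grönwall's inequality and dominated convergence, and its linearization is the Jacobi equation.

Let $y$ be the solution with $y(0)=0$ and $y'(0)=1$. Let $\gamma_\theta$ be the geodesics starting at $\gamma(0)$, parametrized by their initial angle. Along $\gamma$ the Jacobian of the map $(t,\theta)\mapsto\gamma_\theta(t)$ is a positive multiple of $y$.

This map is injective as long as the geodesics are in the interior of $M$. Indeed, chords are shortest paths, and a second intersection would produce a shortest path with a corner. The Jacobian of a continuous injective map cannot take both signs, so $y\ge0$. An interior zero of $y$ would be a double zero, which is impossible. Thus $y>0$ on $(0,\tau)$.

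For $t$ slightly larger than $\tau$, lemma 4 shows that the map agrees with the corresponding map for $g$. The exponential map of $g$ is bi-Lipschitz, so $|y(t)|$ is bounded below for these $t$. Hence $y(\tau)>0$. The solution with initial data $(\delta,1)$ is therefore positive on $[0,\tau]$ for small $\delta>0$. ∎

*Proof of lemma 6.* For smooth functions $v$ supported over the interior of $M'$ we have the Pestov identity
$$\|VXv\|^2-\|Xv\|^2=\|XVv\|^2-(KVv,Vv),\tag{7}$$
with norms taken in the Liouville measure. For smooth metrics see [PSU23]. For $C^{1,1}$ metrics it follows by mollifying the metric, as in [IK23], since the connection converges uniformly and the curvature converges in $L^1$. By density (7) holds for compactly supported $v\in H^1$ with finitely many modes.

Let $\chi$ be smooth, equal to one on $[-1,1]$ and supported in $[-2,2]$. Put $\chi_k=\chi(k/N)$ and $u^N=\sum_k\chi_ku_k$. Then $u^N\to u$ in $H^1$.

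For $|k|\ge2$ we have $X_+u_{k-1}+X_-u_{k+1}=0$. The $k$th mode of $Xu^N$ is therefore
$$(\chi_{k-1}-\chi_{k+1})X_+u_{k-1}.$$
The numbers $k(\chi_{k-1}-\chi_{k+1})$ are uniformly bounded and vanish for $|k|<N-1$. Moreover $\sum_k\|X_+u_k\|^2<\infty$ because $u\in H^1$. Consequently $VXu^N\to VXu$ in $L^2$.

The commutator $[V,X]$ is a Lipschitz vector field, so also $XVu^N\to XVu$ in $L^2$. Hence (7) holds for $u$. Its left side is zero, since $Xu$ has only the modes $\pm1$.

Along almost every chord the function $W=Vu$ belongs to $H_0^1(0,\tau)$. With the positive solution $y$ of lemma 10,
$$\int_0^\tau\big(|W'|^2-K|W|^2\big)\,dt=\int_0^\tau y^2\,\big|(W/y)'\big|^2\,dt .$$
By Santaló's formula and (7), the integral of the left side over all chords is zero. Thus $W/y$ is constant along almost every chord. It vanishes at the endpoints, and so $Vu=0$. ∎
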